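\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\al}{\alpha}
\newcommand{\vep}{\varepsilon}
\newcommand{\ze}{\zeta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\newcommand{\slth}{\widehat{\mathfrak{sl}}_2}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\rem}{\medskip\noindent{\it Remark.} }

\begin{document}

\begin{center}
{\bf\Large Plancherel Theorem for $U_q(\slth)$ and Completeness of\\[1mm]
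the Particle States in the XXZ and Elliptic RSOS Models}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We decompose the Hilbert space tensor product of a level $k$ integrable highest weight module and a level $-k$ lowest weight module of $U_q(\slth)$, for all $k\geq1$ and $0<q<1$. It is a direct integral of tensor products of two-dimensional evaluation modules, with multiplicities counted by restricted paths. The isomorphism is given by the products of type II vertex operators. This proves the completeness of the particle states, which has been conjectural since the beginning of the algebraic analysis of solvable lattice models. As consequences, we obtain the full spectral decomposition of the anti-ferromagnetic XXZ Hamiltonian of any spin in its vacuum and kink sectors, and of the transfer matrix of the fusion RSOS models on their space of states.
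\end{abstract}

\section{Introduction}

In this paper we study the space of states of the anti-ferromagnetic XXZ chains and of the fusion RSOS models. We prove that it is exhausted by the particles which the type II vertex operators create.

The algebraic analysis of these models began with the work of Davies, Foda, Jimbo, Miwa and Nakayashiki \cite{DFJMN}; see also \cite{JM}. They proposed that the space of states of the infinite XXZ chain is the tensor product of a highest weight module and a lowest weight module of $U_q(\slth)$. The type I vertex operators then give the transfer matrix, and products of type II vertex operators give its eigenvectors. This picture was extended to spin $k/2$ in \cite{IIJMNT} and to the RSOS models in \cite{JMO}. Konno introduced the elliptic algebra $U_{q,p}(\slth)$ in order to analyse the fusion RSOS models in the same way \cite{K98}. In \cite{K09} he equipped it with a Hopf algebroid structure and studied the tensor product of two evaluation modules. This structure also turns the vertex operators of the model into intertwiners \cite{K08}.

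The whole scheme rests on another tensor product. Let $V_0,\dots,V_k$ be the integrable highest weight modules of level $k$, and let $V_\ze$ be the two-dimensional evaluation module. One expects
\begin{equation}\label{intro}
V_b\otimes V_a^*\ \cong\ \bigoplus_{n\geq0}\left[\int^\oplus_{|\ze_i|=1}V_{\ze_1}\otimes\cdots\otimes V_{\ze_n}\otimes\C\{\text{restricted paths of length $n$ from $a$ to $b$}\}\right]^{\rm sym}.
\end{equation}
This particle content was predicted from the Bethe ansatz by Faddeev and Takhtajan \cite{FT} and by Reshetikhin \cite{R}. Formula \eqref{intro} is the assertion that the vertex operators diagonalize the model, and it is used whenever a correlation function is expanded in form factors.

Two difficulties have stood in the way. The first is that a product of type II operators diverges on the unit circle and is defined there only by analytic continuation of its matrix elements. It was not known to give a vector of finite norm. The lack of a proof that the creation operators act on the space of states is pointed out in \cite[Sect.3.2]{JMO}. The second is the completeness of these vectors, which is left as a conjecture in \cite{DFJMN,JM}. The closest results we know are algebraic. The crystal limit $q=0$ of \eqref{intro} was established in \cite{DFJMN,IIJMNT}; see also \cite{NY}. At level one, Feigin, Jimbo, Kashiwara, Miwa, Mukhin and Takeyama \cite{FJKMMT} described a filtration of the algebraic tensor product and a functional model for it. Results on type I operators over formal power series in $q$ were obtained by Etingof \cite{E}. For the ferromagnetic chain, whose vacuum is a product state, completeness is a classical theorem of Babbitt and Thomas \cite{BT}.

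Our purpose is to prove \eqref{intro} as a unitary isomorphism, for every level and every $0<q<1$ (Theorem \ref{main}). We then diagonalize the transfer matrix (Theorem \ref{transfer}). We show that this is the spectral decomposition of the actual Hamiltonian of the infinite spin chain (Theorem \ref{hamiltonian}). Finally we prove the particle picture of \cite{JMO} for all fusion RSOS models (Theorem \ref{rsos}).

We use neither a free field realization nor the Bethe ansatz. The main new step is an estimate: the Fourier components of a type II operator grow subexponentially with the degree. It comes from playing the positivity of norms against the exclusion rule $S(1)=-1$ for the scattering matrix. With this estimate, the cyclicity of the trace gives a Wick theorem and hence the norms of the particle states. Completeness is then reduced to an irreducibility statement. The Wick calculus we obtain is that of the Zamolodchikov-Faddeev algebra. The passage from its fields to a von Neumann algebra by analytic vectors follows the construction of wedge-local fields by Schroer and Lechner; see \cite{L}. In that construction the Fock space is the starting point, whereas here it has to be found inside a given space.

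The plan of the text is the following. In Sect.2, we recall the vertex operators and define their normal products. Sect.3 contains the growth estimate. In Sect.4, we prove the Plancherel theorem, and in Sect.5 we apply it to the lattice models. Sect.6 discusses the scope of the results. In Appendix A, we extend the growth estimate to normal products.

\section{Vertex Operators and Normal Products}

In this section, we define the space of states, quote the facts on vertex operators which we need, and deduce the analytic properties of their products.

\subsection{The Space of States}

We fix $0<q<1$ and an integer $k\geq1$. Let $U=U'_q(\slth)$, with the Chevalley generators $e_i,f_i,t_i^{\pm1}$ $(i=0,1)$. We use the comultiplication and the involution
\begin{gather*}
\Delta(e_i)=e_i\otimes1+t_i\otimes e_i,\qquad \Delta(f_i)=f_i\otimes t_i^{-1}+1\otimes f_i,\qquad \Delta(t_i)=t_i\otimes t_i,\\
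t_i^*=t_i,\qquad e_i^*=qt_if_i,\qquad f_i^*=qt_i^{-1}e_i.
\end{gather*}
Since $\Delta$ is a $*$-homomorphism, tensor products of unitary modules are unitary. Inner products are linear in the second argument.

For $0\leq a\leq k$, let $V_a$ be the irreducible module of highest weight $(k-a)\Lambda_0+a\Lambda_1$, with highest weight vector $u_a$. We call $a$ a height. The contravariant form with $\la u_a,u_a\ra=1$ is positive definite. Indeed, the Gram matrices of the monomials in the $f_i$ are continuous in $q\in(0,1]$, have constant rank because the character does not depend on $q$, and are positive semidefinite at $q=1$ \cite[Theorem 11.7]{Kac}.

Set $M=\bigoplus_aV_a$. Let $N$ be the principal degree, so that $Nu_a=0$ and each $f_i$ raises $N$ by one. Let $P_m$ be the projection onto degree $m$. We have $\dim P_mM=e^{O(\sqrt m)}$, and we put
\[
d_a=\tr_{V_a}q^{2N}=d_{k-a}.
\]
We write $\bar V_a$ for the Hilbert space completion and $\widehat V_a$ for the direct product of the homogeneous components.

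By a matrix from $V_a$ to $V_b$ we mean a linear map $X:V_a\to\widehat V_b$. It is homogeneous of degree $j$ if $P_{m'}XP_m=0$ for $m'\neq m+j$. The algebra $U$ acts on matrices by
\[
e_i\cdot X=e_iX-t_iXt_i^{-1}e_i,\qquad f_i\cdot X=[f_i,X]t_i,\qquad t_i\cdot X=t_iXt_i^{-1},
\]
and it acts on a product of homogeneous matrices through $\Delta$.

\begin{dfn}[Space of states]
Let $\cF_{ba}$ be the Hilbert space of matrices from $V_a$ to $V_b$ with
\[
\|X\|^2=\sum_{m,m'}q^{2m}\|P_{m'}XP_m\|_2^2<\infty,
\]
where $\|\ \|_2$ is the Hilbert-Schmidt norm. We set $\cF=\bigoplus_{a,b}\cF_{ba}$. The identity $1_a\in\cF_{aa}$ is called the vacuum.
\end{dfn}

The map $X\mapsto Xq^N$ identifies $\cF$ with the Hilbert-Schmidt operators on $\bar M$. In particular, bounded operators act on $\cF$ by left multiplication. We write
\[
\omega(X)=\tr_M(q^{2N}X)=\la1,X\ra,
\]
so that $\la X,Y\ra=\omega(X^*Y)$. The matrices with finitely many non-zero blocks form the dense submodule $\bigoplus V_b\otimes V_a^*$. The cyclicity of the trace and $q^{2N}e_iq^{-2N}=q^{-2}e_i$ show that it is unitary.

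The generators of $U$ are unbounded. We let them act on infinite sums componentwise and use the following lemma.

\begin{lem}\label{adjoint}
Let $\mathcal H$ be a Hilbert tensor product of modules $\bar V_a$ of any levels, copies of $\cF$ and finite-dimensional unitary modules. Let $x$ belong to the subalgebra $U_i$ generated by $e_i,f_i,t_i^{\pm1}$. Then $\la x\psi,\psi'\ra=\la\psi,x^*\psi'\ra$ whenever these four vectors have finite norm. Consequently, if $y:V_a\to\mathcal H$ and $y':V_{a'}\to\mathcal H$ are $U$-linear, then
\[
\la yv,y'v'\ra=\delta_{aa'}\la yu_a,y'u_{a'}\ra\la v,v'\ra .
\]
\end{lem}

\pf The space $\mathcal H$ is an orthogonal sum of finite-dimensional $U_i$-modules, and the first identity holds in each summand. It follows that $\la yv,y'v'\ra$ is a contravariant pairing of $V_a$ and $V_{a'}$. \qed

\subsection{Type II Vertex Operators}

Let $V=\C v_+\oplus\C v_-$, with $v_\pm$ orthonormal and
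\[
e_1v_-=v_+,\quad f_1v_+=v_-,\quad t_1v_\pm=q^{\pm1}v_\pm,\qquad e_0=f_1,\quad f_0=e_1,\quad t_0=t_1^{-1}.
\]
We obtain $V(z)$ by multiplying $e_0$ by $z$ and $f_0$ by $z^{-1}$. We obtain $V_\ze$ by multiplying both $e_i$ by $\ze^{-1}$ and both $f_i$ by $\ze$. Then $V_\ze\cong V(\ze^{-2})$, and $V_\ze$ is unitary on the unit circle $\T$.

Let $\check R(z):V(z)\otimes V\to V\otimes V(z)$ be the intertwiner fixing $v_+\otimes v_+$, and let $\bar R(z)$ be its composition with the transposition. We have $\check R(1)=1$. The only pole of $\bar R(z)$ is at $z=q^{-2}$. The only pole of $\bar R(z)^{-1}$ is at $z=q^2$. It is simple, and the image of the residue is the trivial submodule of $V(q^2)\otimes V$. With $(z;p)_\infty=\prod_{n\geq0}(1-zp^n)$, we set
\[
R^+(z)=q^{-1/2}\frac{(q^2z;q^4)_\infty^2}{(z;q^4)_\infty(q^4z;q^4)_\infty}\bar R(z),\qquad p_k=q^{2(k+2)}.
\]

A type II vertex operator is an intertwiner $\Psi_{ba}(z):V_a\to V(z)\otimes\widehat V_b$ whose matrix element between $u_a$ and $u_b$ is non-zero and independent of $z$. For type I, the finite-dimensional module stands on the right. We quote the following results of Frenkel and Reshetikhin \cite{FR} and of Date, Jimbo and Okado \cite{DJO}. They are collected, with our comultiplication, in \cite[Sect.3, Appendix 1]{IIJMNT} and \cite[Sect.1]{JMO}. For numerical $q$ see also \cite{EFK}. A type II operator is a type I operator composed with the universal $R$ matrix, so the theory covers products of both types.

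\begin{prop}\label{quoted}
$1)$ Let $W$ be finite-dimensional. An intertwiner $V_a\to W\otimes\widehat V_b$ is determined by its matrix element between $u_a$ and $u_b$. The operator $\Psi_{ba}(z)$ exists exactly when $|a-b|=1$, and it is unique up to a scalar. The same holds for type I.

$2)$ A matrix element of a product of vertex operators with parameters $z_1,\dots,z_n$, read from the left, is a monomial times a power series in the ratios $z_{i+1}/z_i$. The series converges near $0$ and continues meromorphically to $\C^{n-1}$, with poles on hypersurfaces $z_j/z_i={\rm const}$. It is a linear combination, with Laurent polynomial coefficients, of the matrix elements between highest weight vectors.

$3)$ Products along different sequences of heights with the same ends are linearly independent for generic $z_i$. They satisfy
\begin{equation}\label{exchange}
\check R(z_2/z_1)\Psi_{cb}(z_1)\Psi_{ba}(z_2)=\sum_{b'}\Psi_{cb'}(z_2)\Psi_{b'a}(z_1)B^{ca}_{b'b}(z_2/z_1),
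\end{equation}
where $B$ is a meromorphic solution of the face type Yang-Baxter and inversion relations. The analogous relation holds for type I.

$4)$ The function $\Gamma_b(z)=\la u_c,\Psi_{cb}(1)\Psi_{ba}(z)u_a\ra\in V(z)\otimes V$ satisfies the $q$-KZ equation
\begin{equation}\label{qkz}
\Gamma_b(p_kz)=D_bR^+(z)\Gamma_b(z)
\end{equation}
with a constant invertible matrix $D_b$. For two type I operators attached to $V$, the matrix $D_bR^+(z)$ is replaced by one of the form $R^+(p_kz)D_b$.
\end{prop}

Up to a gauge transformation and a scalar, $B$ is the elliptic face weight of nome $p_k$. We shall not need its explicit form.

Write $\Psi_{ba}(1)=\sum_{\vep,j}v_\vep\otimes\Psi^\vep_{ba,j}$, where $\Psi^\vep_{ba,j}$ has degree $j$. For a label $\al=(\vep,b,a)$ with $\vep=\pm1$ and $|a-b|=1$, we set
\[
\phi_{\al,j}=(-q^{1/2})^j\,\Psi^{-\vep}_{ba,j},\qquad \bar\al=(-\vep,a,b).
\]
By weight conservation $\phi_{\al,j}$ vanishes unless
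\begin{equation}\label{parity}
j\equiv(b-a-\vep)/2\pmod 2 .
\end{equation}
Only pairs $(\al,j)$ satisfying \eqref{parity} are considered below.

\begin{lem}\label{modes}
The map $v_\vep\ze^j\mapsto q^{j/2}\phi_{\al,j}$ is $U$-linear, where $U$ acts on the left-hand side as on $V_\ze$. The vertex operators can be normalized so that
\begin{equation}\label{star}
\phi_{\al,j}^*=(-1)^j\phi_{\bar\al,-j}.
\end{equation}
\end{lem}

\pf For $(e,f,t)=(e_1,f_1,t_1)$, the intertwining relations are $\Psi^\pm t=q^{\pm1}t\Psi^\pm$ and
\[
\Psi^+e=qe\Psi^++\Psi^-,\quad \Psi^-e=q^{-1}e\Psi^-,\quad \Psi^+f=f\Psi^+,\quad \Psi^-f=f\Psi^-+t^{-1}\Psi^+.
\]
For the index $0$ the superscripts are interchanged. Hence $e\cdot\Psi_j^+=-q^{-1}\Psi^-_{j-1}$, $f\cdot\Psi^-_{j-1}=-q\Psi^+_j$ and $e\cdot\Psi^-=f\cdot\Psi^+=0$. This is the first assertion.

Taking adjoints, we find that $Y^\pm=(\Psi_{ab}^\mp)^*$ satisfy the same relations, except that
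\[
Y^+e=qeY^+-qY^-,\qquad Y^-f=fY^--q^{-1}t^{-1}Y^+.
\]
By uniqueness, $(\Psi^{-\vep}_{ab,-j})^*$ is a constant multiple of $(-q)^j\Psi^\vep_{ba,j}$. For $b=a+1$ we rescale $\Psi_{ab}$ so that the constant is $1$. This gives \eqref{star} for one orientation of the edge, and the adjoint identity gives it for the other. \qed

\subsection{Normal Products}

A restricted path of length $n$ from $a$ to $b$ is a sequence of heights $(a_0,\dots,a_n)$ with $a_0=b$, $a_n=a$ and $|a_{i-1}-a_i|=1$. Let $E_n^{ba}$ be the tensor product of $V^{\otimes n}$ with the space having these paths as an orthonormal basis, and set $E_n=\bigoplus E_n^{ba}$. We write the basis vectors as $\al_1\cdots\al_n$, with $\al_i=(\vep_i,a_{i-1},a_i)$. The space $E_0$ is spanned by the $1_a$.

A monomial is a function $\al_1\cdots\al_n\,\ze^j$, where $\ze^j=\ze_1^{j_1}\cdots\ze_n^{j_n}$ and each $(\al_i,j_i)$ satisfies \eqref{parity}. Its degree is $\sum j_i$, and we put $\|j\|=\sum|j_i|$. By a test function we mean a square integrable function $\T^n\to E_n$ whose Fourier series contains only such monomials. Integrals over $\T^n$ are taken with the Haar probability measure. The algebra $U$ acts on test functions pointwise, through $V_{\ze_1}\otimes\cdots\otimes V_{\ze_n}$. The tensor product of test functions concatenates the paths, and it is zero if the heights do not match.

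For a Laurent polynomial $\xi$ in one variable, we define $\phi(\xi)$ linearly by $\phi(\al\ze^j)=\phi_{\al,j}$. We define $\xi^*$ anti-linearly by $(\al\ze^j)^*=(-1)^j\bar\al\ze^{-j}$. Thus $\phi(\xi)^*=\phi(\xi^*)$.

Put $\phi_\al(\ze)=\sum_j\phi_{\al,j}\ze^{-j}$. For $v,v'\in M$, let $\cG=\cG_{v',v}$ be the $E_n^*$-valued meromorphic function with components
\[
\la v',\phi_{\al_1}(\ze_1)\cdots\phi_{\al_n}(\ze_n)v\ra .
\]
Each $\phi_\al(\ze)$ is a monomial times a component of $\Psi(q\ze^{-2})$. So the series for $\cG$ converges when the ratios $\ze_i/\ze_{i+1}$ are small.

\begin{prop}\label{analytic}
$1)$ There is a meromorphic function $S(x)\in{\rm End}\,E_2$, preserving the weight and the ends of the paths, such that
\[
\cG(\dots,\ze_i,\ze_{i+1},\dots)=\cG(\dots,\ze_{i+1},\ze_i,\dots)\,S_i(\ze_i/\ze_{i+1}),
\]
where $S_i$ acts on the labels $\al_i,\al_{i+1}$. It is holomorphic in $q<|x|<q^{-1}$, and $S(1)=-1$.

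$2)$ Let $i<j$. The only poles of $\cG$ of the form $\ze_i/\ze_j=\gamma$ with $|\gamma|\leq1$ are simple poles with $\gamma=\pm q$. In particular $\cG$ is holomorphic near $\T^n$.

$3)$ For $n=2$, the residue at $\ze_1=\pm q\ze_2$ is supported on closed paths. On each of them it is the identity operator times a $U$-invariant functional on $V_{\ze_1}\otimes V_{\ze_2}$. For general $n$, the residue at $\ze_i=\pm q\ze_{i+1}$ is obtained by inserting this operator.
\end{prop}

\pf Let $\Gamma(z)$ be the matrix with columns $\Gamma_b(z)$. It is holomorphic and injective for small $z\neq0$. We iterate \eqref{qkz} in the form
\[
\Gamma_b(z)=R^+(z)^{-1}D_b^{-1}\Gamma_b(p_kz).
\]
This shows that $\Gamma$ is holomorphic and injective outside $q^{2\Z}$, and also for $0<|z|<q^2$. At $z=q^2$ it has at most a simple pole, with residue in the trivial submodule. Near $z=1$ we have $\Gamma(z)=(1-z)\Gamma'(z)$, with $\Gamma'$ holomorphic and injective.

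By \eqref{exchange}, $\check R(z)\Gamma(z)=\Gamma(z^{-1})B(z)$. Hence $B$ is holomorphic for $q^2<|z|<q^{-2}$, and $B(1)=-1$. The matrix $S(x)$ is the tensor product of the transpose of $\check R(x^2)^{-1}$ with $B(x^2)$, transformed by the monomial factors relating $\phi$ to $\Psi$. This proves 1).

By Proposition \ref{quoted} 2), assertion 2) holds for $n=2$. The residue of $\Psi_{cb}(1)\Psi_{ba}(z)$ at $z=q^2$ is an intertwiner whose matrix element between the highest weight vectors is an invariant vector. By Proposition \ref{quoted} 1), it is this vector times the identity if $c=a$, and zero otherwise. This is 3) for $n=2$.

For general $n$, first let $j=i+1$. Keep $\ze_i/\ze_{i+1}$ bounded and expand $\cG$ in the other successive ratios, taken small. Each coefficient is a finite sum of matrix elements of a product of two operators. So the order and the residue of the pole are given by the case $n=2$. For $j>i+1$, move $\ze_j$ next to $\ze_i$ by 1). The factors $S(\ze_l/\ze_j)$ with $i<l<j$ are regular at a generic point of the hypersurface. \qed

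\medskip
By Proposition \ref{quoted} 3), the operators
\[
(s_iF)(\dots,\ze_i,\ze_{i+1},\dots)=S_i(\ze_{i+1}/\ze_i)F(\dots,\ze_{i+1},\ze_i,\dots)
\]
define an action of the symmetric group $\mathfrak S_n$ on test functions, commuting with $U$. Let $\cO_n$ be the space of test functions holomorphic in the open polyannulus $q^{1/2}<|\ze_i|<q^{-1/2}$. It is stable under $\mathfrak S_n$ by Proposition \ref{analytic} 1).

\begin{dfn}[Normal products and particle states]
For a test function $F$, we define the matrices $\no F$ and $\iota(F)$ by
\[
\la v',\no F\,v\ra=\int_{\T^n}\cG_{v',v}(\ze)F(\ze),\qquad \iota(F)=q^{N/2}\,\no F\,q^{-N/2}.
\]
\end{dfn}

We have $\no{s_iF}=\no F$. If $F$ is homogeneous, then $\no F$ is homogeneous of the same degree. The map $\iota$ is $U$-linear by Lemma \ref{modes}, since the intertwining relations persist under analytic continuation. Up to normalization, the $\iota(F)$ are the wave packets of the $n$-particle states of \cite{DFJMN,IIJMNT}.

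\begin{prop}\label{wick}
There are constants $c_{ba}>0$ with the following property. For $\xi=\al\ze^j$, $\al=(\vep,b,a)$, and $F\in\cO_n$, put
\begin{equation}\label{contraction}
\partial_{\xi^*}F=c_{ba}\,q^{-j}\sum_{i=1}^n(s_1s_2\cdots s_{i-1}F)_{\al,j}\ \in\cO_{n-1},
\end{equation}
where the subscript denotes the coefficient of $\al\ze_1^j$ in the first variable. Then, for every monomial $\xi$,
\begin{equation}\label{left}
\phi(\xi)\,\no F=\no{\xi\otimes F}+\no{\partial_\xi F}.
\end{equation}
Similarly, $\no F\,\phi(\xi)-\no{F\otimes\xi}$ is the normal product of an element of $\cO_{n-1}$.
\end{prop}

\pf A matrix element of the left-hand side of \eqref{left} is the integral of $\cG(\ze_0,\dots,\ze_n)(\xi\otimes F)$, with $\ze_0$ on a small circle and the other variables on $\T$. Move $\ze_0$ to $\T$. For generic $\ze_1,\dots,\ze_n$ we cross only the simple poles $\ze_0=\pm q\ze_i$. We bring $\ze_i$ to the first position by Proposition \ref{analytic} 1) and apply 3). This gives \eqref{left}, with constants $c_\al$ in place of $c_{ba}$. Right multiplication is treated in the same way, starting from a large circle.

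For $n=1$ we obtain
\begin{equation}\label{two}
\phi_{\al,j}^*\phi_{\al,j}=\no{(\al\ze^j)^*\otimes\al\ze^j}+c_\al q^{-j}1_a\qquad(j\in\Z).
\end{equation}
The matrix elements of the normal product tend to $0$ as $j\to\infty$, so $c_\al\geq0$. An invariant functional on $V_{\pm q\ze}\otimes V_\ze$ kills $e_1(v_-\otimes v_-)$. Hence its values on $v_+\otimes v_-$ and $v_-\otimes v_+$ have the same modulus, and $c_\al$ does not depend on $\vep$.

Suppose $c_\al=0$. Then the series $\sum_j\|\phi_{\al,j}u_a\|^2x^j$ converges at $x=1$ for both $\vep$. It vanishes there, because $\Gamma(1)=0$. This contradicts $\Psi_{ba}u_a\neq0$. \qed

\medskip
We multiply $\Psi_{ba}$ and $\Psi_{ab}$ by a common positive number so that $c_{ba}c_{ab}=1$.

\section{Growth of the Fourier Components}

In this section, we prove the estimate on which the rest of the paper depends. The letter $C$ denotes a constant which may change from line to line.

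\begin{thm}\label{growth}
For every $\eta>0$ there is a constant $C$ such that, for all $\al,j,m$,
\[
\|\phi_{\al,j}P_m\|_2\leq C\,q^{-|j|/2-\eta m}.
\]
\end{thm}

\pf We derive linear relations between the norms. If the estimate fails, a rescaled limit will be a non-negative solution of the homogeneous relations, and $S(1)=-1$ will exclude it.

Put $g_{\al,j}(m)=\|\phi_{\al,j}P_m\|_2^2$ and
\[
G_{\al,j}(m)=g_{\al,j}(m)-c_{ba}q^{-j}\dim P_mV_a,\qquad \al=(\vep,b,a).
\]
Both are set to zero if $m<0$ or if \eqref{parity} fails. Let $G_j(m)$ be the real vector with these components. By \eqref{two}, the components of $\sum_jG_j(m)x^j$ are, up to fixed signs, those of the trace of $\cG$ over $P_mM$, expanded on $|x|=1$ with $x=\ze_1/\ze_2$. The remaining components of that trace vanish, because they have non-zero weight or belong to a path which is not closed. Hence Proposition \ref{analytic} 1) gives
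\begin{equation}\label{conv}
G_j(m)=\sum_{l\in\Z}A_{j+l}\,G_l(m),
\end{equation}
where the matrix function $A(x)=\sum_lA_lx^l$ is holomorphic in $q<|x|<q^{-1}$ and satisfies $A(1)=-1$.

Fix $y\in(q,1)$, set $\beta=q/y$, and choose $\rho$ with $q<\rho<\min(\beta,y)$. Then $|A_l|\leq C\rho^{|l|}$. For $\beta\leq\gamma\leq y^{-1}$ and $j\geq0$ we therefore have
\begin{equation}\label{elem}
\sum_{l\geq0}|A_{j+l}|\,\beta^{-l}+\sum_{l>0}|A_{j-l}|\,\gamma^{-l}\leq C\gamma^{-j}.
\end{equation}
By \eqref{star}, $g_{\al,-l}(m)=g_{\bar\al,l}(m-l)$. Since $\dim P_mM\leq Cy^{-m}$, this yields
\begin{equation}\label{reflect}
G_{\al,-l}(m)=G_{\bar\al,l}(m-l)+O(y^{-m}\beta^{-l})\qquad(l\geq0).
\end{equation}

We claim that
\[
\mu(m)=y^m\sup_{j\geq0}\beta^j|G_j(m)|
\]
is bounded. Each $\mu(m)$ is finite, since the $G_j(m)$ are Fourier coefficients of an analytic function. If the claim is false, there are $m_\nu\to\infty$ with $\mu_\nu=\mu(m_\nu)=\max_{m\leq m_\nu}\mu(m)\to\infty$. For integers $t\geq0$ put
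\[
w^\nu_j(t)=\mu_\nu^{-1}\,y^{m_\nu-t}\,G_j(m_\nu-t).
\]
These vectors satisfy \eqref{conv} for each $t$. For $l\geq0$, uniformly in $t$,
\begin{equation}\label{rescaled}
|w_l^\nu(t)|\leq\beta^{-l},\qquad w^\nu_{\al,-l}(t)=y^l\,w^\nu_{\bar\al,l}(t+l)+O(\beta^{-l}/\mu_\nu).
\end{equation}
Apply \eqref{elem} with $\gamma=\beta/y$ to the main terms and with $\gamma=\beta$ to the error. We get
\[
\beta^j|w_j^\nu(0)|\leq C(y^j+\mu_\nu^{-1})\qquad(j\geq0).
\]
The supremum of the left-hand side is $1$. For large $\nu$ it is therefore attained in a fixed finite range of $j$.

Pass to a subsequence along which every $w_j^\nu(t)$ converges, say to $w_j(t)$. Then $w_j(0)\neq0$ for some $j$. By dominated convergence the limit satisfies \eqref{conv}, and it satisfies \eqref{rescaled} without the error term. Moreover $g\geq0$ gives $w^\nu_{\al,j}(t)\geq-Cq^{-j}/\mu_\nu$, so all components of $w_j(t)$ are non-negative.

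Suppose that $|w_j(t)|\leq C\gamma^{-j}$ for all $j,t\geq0$, with some $\gamma\in[\beta,1]$. Then $|w_{-l}(t)|\leq C(\gamma/y)^{-l}$. By \eqref{conv} and \eqref{elem}, the assumed bound holds with $\gamma/y$ in place of $\gamma$. Starting from $\gamma=\beta$, we reach $\gamma>1$ after finitely many steps. Thus $\sum_{j\in\Z}w_j(0)$ converges absolutely. Summing \eqref{conv} over $j$, we obtain
\[
\sum_jw_j(0)=A(1)\sum_jw_j(0)=-\sum_jw_j(0).
\]
This is impossible for non-negative vectors which are not all zero. The claim follows.

Since $\beta>q$, the claim gives $g_{\al,j}(m)\leq Cy^{-m}q^{-j}$ for $j\geq0$. The case $j<0$ follows from $g_{\al,-l}(m)=g_{\bar\al,l}(m-l)$. As $y$ can be taken arbitrarily close to $1$, the theorem is proved. \qed

\medskip
For normal products we need the following form of the estimate, in which the exponent of $\|j\|$ is strictly less than $1/2$.

\begin{prop}\label{normalgrowth}
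For every $n$ and $\eta>0$ there are $\delta>0$ and $C$ such that every monomial $F=\al_1\cdots\al_n\ze^j$ satisfies, in the operator norm,
\[
\|P_{m'}\,\no F\,P_m\|\leq C\,q^{-\eta(m+m')}\,q^{-(1/2-\delta)\|j\|}.
\]
\end{prop}

Its proof is postponed to Appendix A. We have
\[
\|\iota(F)\|^2=\sum_{m,m'}q^{m+m'}\|P_{m'}\,\no F\,P_m\|_2^2 .
\]
The Laurent coefficients of $F\in\cO_n$ are $O(q^{(1/2-\delta')\|j\|})$ for every $\delta'>0$. Hence we obtain the following.

\begin{cor}\label{finite}
For $F\in\cO_n$, the matrix $\iota(F)$ belongs to $\cF$. The series for $\iota(F)$ obtained by expanding $F$ in monomials converges absolutely in $\cF$.
\end{cor}

\section{The Plancherel Theorem}

In this section, we compute the inner products of the particle states and prove that they span $\cF$.

\subsection{Orthogonality}

\begin{prop}\label{vanish}
For $n\geq1$ and $F\in\cO_n$, we have $\omega(\no F)=0$.
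\end{prop}

\pf We use induction on $n$. The case $n=1$ is clear, since $\phi_{\al,j}$ changes the height. Let $n\geq2$. By Proposition \ref{normalgrowth},
\[
\omega(\no F)=\sum_j\ell_jF_j\qquad\text{for }F=\sum_jF_j\ze^j\in\cO_n,
\]
where $\ell_j\in E_n^*$ vanishes unless $\sum j_i=0$, and
\begin{equation}\label{ell}
|\ell_j|\leq Cq^{-\lambda\|j\|}
\end{equation}
with some $\lambda=\lambda_0\in[0,1/2)$. We first improve \eqref{ell} to a negative $\lambda$.

Write a monomial as $\xi\otimes F'$, with $\xi$ of degree $j_1$. The cyclicity of the trace gives
\[
\omega(\phi(\xi)\,\no{F'})=q^{2j_1}\,\omega(\no{F'}\,\phi(\xi)).
\]
Apply Proposition \ref{wick} to both sides. For $n\geq3$ the contractions do not contribute, by the induction hypothesis. So, up to the cyclic permutation of the labels,
\[
\ell_{j_1,\dots,j_n}=q^{2j_1}\ell_{j_2,\dots,j_n,j_1}.
\]
For $n=2$ the same holds with an error $O(q^{j_1})$, by \eqref{two}.

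Set $\theta=1/2-\lambda_0$ and $b_r(j)=j_1+\dots+j_r$. If \eqref{ell} holds with $0\leq\lambda\leq\lambda_0$, then for each $r$
\begin{equation}\label{cyc}
|\ell_j|\leq Cq^{\theta b_r(j)-\lambda\|j\|}.
\end{equation}
For $b_r(j)\leq0$ this is weaker than \eqref{ell}, and for $b_r(j)>0$ it follows from the cyclicity.

Given $j$ with $\sum j_i=0$, choose $\sigma\in\mathfrak S_n$ which moves the positive entries of $j$ to the first $r$ places. Then $b_r(\sigma j)=\|j\|/2$. The operator $\sigma$ maps $\al_1\cdots\al_n\ze^j$ to $S_\sigma(\ze)\,\al_1\cdots\al_n\ze^{\sigma j}$, where $S_\sigma$ is a product of the matrices $S_i$. The function $S_\sigma$ is holomorphic in the open polyannulus and homogeneous of degree zero. Its coefficient of $\ze^l$ is thus $O(q^{(1/2-\theta/4)\|l\|})$, and the exponents which occur satisfy $|b_r(l)|\leq\|l\|/2$. From $\no{\sigma F}=\no F$ and \eqref{cyc} we get
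\[
|\ell_j|\leq C\,q^{(\theta/2-\lambda)\|j\|}\sum_{l\in\Z^n}q^{(1/2-3\theta/4-\lambda)\|l\|}.
\]
The sum converges, since $1/2-\lambda\geq\theta$. Hence \eqref{ell} holds with $\lambda-\theta/2$. After finitely many steps it holds with $\lambda<0$.

Consequently $\ell(\ze)=\sum_j\ell_j\ze^{-j}$ is a continuous function on $\T^n$, and
\[
\la1,\iota(F)\ra=\omega(\no F)=\int_{\T^n}\ell(\ze)F(\ze).
\]
The vector $1$ is $U$-invariant and $\iota$ is $U$-linear. By Lemma \ref{adjoint}, $\ell(\ze)$ is a $U$-invariant functional for every $\ze$. But $V_{\ze_1}\otimes\cdots\otimes V_{\ze_n}$ is irreducible for $\ze\in\T^n$ \cite{CP}, and it is not trivial. Therefore $\ell=0$. \qed

\begin{thm}\label{gram}
The operators $s_i$ are unitary. Let $F\in\cO_n$ and $F'\in\cO_{n'}$ take values in $E_n^{ba}$ and $E_{n'}^{ba}$, respectively. Then
\begin{equation}\label{gramformula}
\la\iota(F),\iota(F')\ra=\delta_{nn'}\sqrt{d_ad_b}\,\sum_{\sigma\in\mathfrak S_n}\la F,\sigma F'\ra_{L^2}.
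\end{equation}
\end{thm}

\pf We may assume $n\leq n'$, and we use induction on $n$ for the orthogonality. By Corollary \ref{finite} it suffices to treat monomials. Let $F=\xi_1\otimes\cdots\otimes\xi_n$ have the path $(a_0,\dots,a_n)$.

By \eqref{left}, $\no F$ differs from $\phi(\xi_1)\cdots\phi(\xi_n)$ by normal products of homogeneous functions of fewer than $n$ variables. These are orthogonal to $\no{F'}$ by induction. Hence
\[
\la\no F,\no{F'}\ra=\omega\bigl(\phi(\xi_n^*)\cdots\phi(\xi_1^*)\,\no{F'}\bigr).
\]
Expand the right-hand side by \eqref{left}. By Proposition \ref{vanish}, only a term without variables can contribute. There is none if $n<n'$. If $n=n'$, it is $\partial_{\xi_n^*}\cdots\partial_{\xi_1^*}F'$. The successive sums in \eqref{contraction} produce every element of $\mathfrak S_n$ exactly once, and the powers of $q$ cancel against those in $\iota$. We obtain \eqref{gramformula} with
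\[
d_a\prod_{i=1}^nc_{a_{i-1}a_i}\qquad\text{in place of}\qquad\sqrt{d_ad_b}.
\]

For $n=1$, the norm $\|\iota(\xi)\|=\|q^{N/2}\phi(\xi)q^{N/2}\|_2$ is unchanged under $\xi\mapsto\xi^*$. Thus $d_ac_{ba}=d_bc_{ab}$, that is, $c_{ba}=(d_b/d_a)^{1/2}$. The product above therefore telescopes to $\sqrt{d_ad_b}$.

Finally, the left-hand side of \eqref{gramformula} is Hermitian. For $n=2$ this shows that the involution $s_1$ is self-adjoint. So $S(x)$ is unitary on $\T$, and all the $s_i$ are unitary. \qed

\subsection{Completeness}

\begin{lem}\label{cyclic}
The vector $u_0$ generates $M$ under the operators $\phi_{\al,j}$.
\end{lem}

\pf Let $M'$ be the subspace which it generates. It contains every $u_a$, by the definition of the vertex operators. The degree one part of $V_0$ is spanned by $f_0u_0$, so
\[
\Psi_{01}(1)u_1=\gamma\,v_+\otimes u_0+\gamma'\,v_-\otimes f_0u_0+\cdots,\qquad\gamma\neq0.
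\]
This vector is killed by $e_0$, which forces $\gamma'\neq0$. Hence $f_0u_0\in M'$, and every Chevalley generator maps $u_0$ into $M'$. By Lemma \ref{modes}, the action of $U$ on matrices preserves the algebra generated by the $\phi_{\al,j}$. Therefore $M'$ is a $U$-submodule, and $M'=M$. \qed

\medskip
Let $\cL_n^{ba}$ be the Hilbert space of $\mathfrak S_n$-invariant test functions with values in $E_n^{ba}$. The following is our main result.

\begin{thm}\label{main}
Let $k\geq1$, $0<q<1$ and $0\leq a,b\leq k$. The map
\[
\bigoplus_{n\geq0}\cL_n^{ba}\longrightarrow\cF_{ba},\qquad (F_n)\longmapsto(d_ad_b)^{-1/4}\sum_{n\geq0}\frac{\iota(F_n)}{\sqrt{n!}},
\]
is a unitary isomorphism. It is $U$-linear on each summand.
\end{thm}

\pf By Theorem \ref{gram}, the map is an isometry on the symmetric functions in the $\cO_n$, and these are dense. Its continuous extension is still given by $\iota$, since each matrix element of $\iota(F)$ is continuous in $F\in L^2$. It remains to show that the image $\mathcal K\subset\cF$, summed over $a$ and $b$, is all of $\cF$.

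Let $\mathcal D$ be the span of the $\iota(F)$ with $F\in\cO_n$ homogeneous and $n$ arbitrary. It is dense in $\mathcal K$. By \eqref{left}, it is stable under left multiplication by $\phi(\xi)$ for every Laurent polynomial $\xi$. For a monomial $\xi$ and $F\in\cO_n$ we have
\[
\|\xi\otimes F\|_{L^2}\leq\|F\|_{L^2},\qquad \|\partial_\xi F\|_{L^2}\leq C_\xi\,n\,\|F\|_{L^2}.
\]
By \eqref{gramformula}, left multiplication by $\phi(\xi)$ thus has norm at most $C_\xi\sqrt{n+1}$ on the part of $\mathcal D$ with at most $n$ particles. For $X$ in this part,
\begin{equation}\label{entire}
\|\phi(\xi)^lX\|\leq C_\xi^{\,l}\sqrt{(n+l)!}\,\|X\|.
\end{equation}

Let $\xi=\xi^*$. Taking $X=1$ in \eqref{entire}, we see that every vector of $M$ is an entire vector for the symmetric operator $\phi(\xi)$. By Nelson's theorem \cite[Theorem X.39]{RS}, $\phi(\xi)$ is essentially self-adjoint on $M$. For $X\in\mathcal D$, the exponential series for $e^{i\phi(\xi)}X$ converges in $\cF$ by \eqref{entire}, and its terms lie in $\mathcal D$. Hence $\mathcal K$ is stable under left multiplication by the von Neumann algebra $\mathcal M$ on $\bar M$ generated by the unitaries $e^{i\phi(\xi)}$ and the projections $1_a$.

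We show that the commutant $\mathcal M'$ consists of scalars. The group $e^{i\theta N}$ normalizes $\mathcal M$, and hence $\mathcal M'$. So the homogeneous components of an element of $\mathcal M'$ belong to $\mathcal M'$. Let $Y\in\mathcal M'$ be homogeneous. Replacing $Y$ by $Y^*$ if necessary, we may assume that its degree is not positive. Then $Yu_0=\gamma u_0$ for some scalar $\gamma$. The operator $Y$ preserves $M$ and commutes there with every $\phi(\xi)$ such that $\xi=\xi^*$. It therefore commutes with every $\phi_{\al,j}$. Lemma \ref{cyclic} gives $Y=\gamma$.

Thus $\mathcal M$ is the algebra of all bounded operators on $\bar M$. Since $1\in\mathcal K$, the space $\mathcal K$ contains all matrices with finitely many non-zero blocks. Hence $\mathcal K=\cF$. \qed

\medskip
Parseval's identity for a matrix of rank one gives the following sum rule.

\begin{cor}
Let $v\in V_a$ and $v'\in V_b$ be unit vectors of degrees $m$ and $m'$. Then
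\[
\sum_{n\geq0}\frac1{n!}\sum_{\al_1,\dots,\al_n}\int_{\T^n}\bigl|\la v',\phi_{\al_1}(\ze_1)\cdots\phi_{\al_n}(\ze_n)v\ra\bigr|^2=q^{-m-m'}\sqrt{d_ad_b}.
\]
\end{cor}

\section{Diagonalization of the Lattice Models}

In this section, we combine Theorem \ref{main} with the type I vertex operators and obtain the spectra of the vertex and RSOS models.

\subsection{Type I Vertex Operators}

Let $W$ be the irreducible $(s+1)$-dimensional module on which $e_0=f_1$, $f_0=e_1$ and $t_0=t_1^{-1}$. It is unitary, and we define $W(z)$ and $W_\ze$ as for $V$. We need the two cases $s=1$ and $s=k$. There is an intertwiner
\[
\Phi_{ba}:V_a\to\widehat V_b\otimes W,
\]
unique up to a scalar, exactly when $|a-b|=1$ in the first case and $b=k-a$ in the second \cite{DJO}. We put $\Phi(w)=w^N\Phi w^{-N}=\sum_j\Phi_jw^j$. This is an intertwiner for $W_{1/w}$. By its components we mean those in an orthonormal weight basis of $W$.

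\begin{lem}\label{typeI}
The operators $\Phi_{ba}$ can be normalized so that, for each $b$, they define a unitary map $\bigoplus_a\bar V_a\to\bar V_b\otimes W$. The operator $\Phi(q^{-1})$ is bounded. For fixed finite vectors $v,v'$ and every $\eta>0$, we have as $j\to\infty$
\begin{equation}\label{decay}
\|\Phi_jv\|=O(q^{(3/2-\eta)j}),\qquad\|(\Phi_{-j})^*v'\|=O(q^{(1/2-\eta)j}).
\end{equation}
\end{lem}

\pf The dual of $W$ is isomorphic to $W(q^{-2})$ \cite[(1.2)]{JMO}. By uniqueness, the adjoints of the components of $\Phi_{ba}$ are non-zero multiples of the components of $\Phi_{ab}(q^{-1})$. Hence $\sum_j\|\Phi_jv\|^2x^j$ is a combination of two-point functions at $z_2/z_1=q^2x^2$.

The two-point functions of type I have no poles in $0<|z_2/z_1|<q^{-4}$. For $s=1$ this follows from Proposition \ref{quoted} 4), since $q^2/p_k\geq q^{-4}$. For $s=k$ they are Laurent polynomials times $(p_kz;q^4)_\infty/(q^4z;q^4)_\infty$, where $z=z_2/z_1$ \cite[(3.27)]{IIJMNT}. This proves \eqref{decay}. By Lemma \ref{adjoint}, we can normalize the $\Phi_{ba}$ to be isometries, and for fixed $b$ their images are orthogonal. Then $\Phi^*$, and hence $\Phi(q^{-1})$, is bounded.

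For the surjectivity, consider the exchange relation for $\Phi_{ba}(w)\Phi_{ab}(1)$ near $w=q^{-1}$. The products in both orders are regular there. The $R$ matrix of $W\otimes W$ has a simple pole, whose residue factors through the trivial module. After identifying one factor with the dual of $W$, the residue of the left-hand side becomes a non-zero multiple of the identity of $\bar V_b\otimes W$. The products on the right-hand side become non-zero multiples of the projections $\Phi_{ba'}\Phi_{ba'}^*$. These are linearly independent, so their coefficients have at most simple poles. The identity is therefore a linear combination of these orthogonal projections, and hence it is their sum. \qed

\subsection{The Transfer Matrix and the XXZ Hamiltonian}

Take $s=k$, so that $\Phi:\bar M\to\bar M\otimes W$ is unitary. The transfer matrix of the spin $k/2$ vertex model \cite{DFJMN,IIJMNT} is
\[
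T(w)X=\Phi(w)^*(X\otimes1)\Phi(w),\qquad|w|=1.
\]
It is a bounded operator on $\cF$, because $\Phi$ and $q^{-N}\Phi q^N$ are bounded. We set
\[
\tau(\ze)=\ze\,\frac{(q\ze^{-2};q^4)_\infty(q^3\ze^2;q^4)_\infty}{(q\ze^2;q^4)_\infty(q^3\ze^{-2};q^4)_\infty},\qquad
\epsilon(\ze)=\ze\frac{d}{d\ze}\log\tau(\ze)=\sum_{n\in\Z}\frac{2q^n}{1+q^{2n}}\,\ze^{2n}.
\]
On $\T$ we have $|\tau|=1$. Also $\epsilon(e^{i\theta})=\frac{2K}{\pi}{\rm dn}\frac{2K\theta}{\pi}>0$, with the Jacobi function of nome $q$ and its quarter period $K$.

\begin{thm}\label{transfer}
The operators $T(w)$ are unitary, and for every test function $F$
\[
T(w)\,\iota(F)=\iota\Bigl(\prod_{i=1}^n\tau(w\ze_i)\,F^\flat\Bigr).
\]
Here $\flat$ reflects each path by $a\mapsto k-a$ and multiplies it by a phase depending only on the path.
\end{thm}

\pf Put $\chi_\al(\ze)=\phi_\al(q^{-1/2}\ze)$. The matrix elements of $\iota(F)$ are integrals of products of these operators. The commutation relation between the two types \cite[Sect.3.3]{JMO} reads, in the principal gradation,
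\begin{equation}\label{mixed}
\chi_{(\vep,b,a)}(\ze)\,\Phi(w)=\kappa_{ba}\,\tau(w\ze)\,\Phi(w)\,\chi_{(\vep,k-b,k-a)}(\ze).
\end{equation}
The non-zero constants $\kappa_{ba}$ come from our normalizations. This is an identity of meromorphic matrix elements, and we have to check that it applies to products of operators.

By Theorem \ref{growth} and \eqref{decay}, the series for a matrix element of $\chi(\ze)\Phi(w)$ converges for $0<|w\ze|<q^{-1/2}$. The series for $\Phi(w)\chi(\ze)$ converges for $|w\ze|>q^{1/2}$. As in the proof of Proposition \ref{analytic} 2), it follows that $\chi(\ze_1)\cdots\chi(\ze_n)\Phi(w)$ has no poles for $\ze\in\T^n$ and $0<|w|\leq1$. Likewise $\Phi(w)\chi(\ze_1)\cdots\chi(\ze_n)$ has none for $|w|\geq1$. So on $|w|=1$ both are the sums of their expansions over the intermediate degree, uniformly in $\ze$. Integrating \eqref{mixed}, we obtain
\[
(\iota(F)\otimes1)\Phi(w)=\Phi(w)\,\iota\Bigl(\prod_i\tau(w\ze_i)\,F^\flat\Bigr),
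\]
where $\flat$ includes the product of the $\kappa_{ba}$ along the path. This is the asserted formula.

By Theorem \ref{main}, $T(w)$ preserves the number of particles and has dense range. Since $T(w)1_a=1_{k-a}$ and $d_a=d_{k-a}$, it preserves $\omega$. On bounded operators it is a $*$-homomorphism, so $\|T(w)X\|^2=\omega(T(w)(X^*X))=\|X\|^2$. Hence $T(w)$ is unitary. The case $n=1$ gives $|\kappa_{ba}|=1$. \qed

\medskip
We now identify the spin chain. Write $T=T(1)$. For $o\in{\rm End}\,W$, let $o_1$ be left multiplication by $\Phi^*(1\otimes o)\Phi$, and put $o_n=T^{n-1}o_1T^{1-n}$ for $n\in\Z$. Let $\Phi^{[n]}:\bar M\to\bar M\otimes W^{\otimes n}$ be the $n$-fold composition of $\Phi$. For $n\geq1$, the operator $o_n$ is left multiplication by
\[
\Phi^{[n]*}\,(1\otimes o\otimes1^{\otimes(n-1)})\,\Phi^{[n]}.
\]
Hence operators at different sites commute. We obtain a representation of the local operators of the two-sided chain on each $\cF_{ba}$, and $T$ implements the translation.

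Let $R_W(w):W_{1/w}\otimes W\to W\otimes W_{1/w}$ be the intertwiner fixing the product of the highest vectors. It is unitary for $|w|=1$. The Hamiltonian of the spin $k/2$ XXZ chain is the formal sum $\mathsf H=\sum_nh_{n+1,n}$, where $h=-R_W'(1)$. For $k=1$,
\[
h=\frac q{1-q^2}\Bigl(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y+\frac{q+q^{-1}}2(\sigma^z\otimes\sigma^z-1)\Bigr).
\]

\begin{thm}\label{hamiltonian}
Let $H$ be the self-adjoint operator on $\cF$ which corresponds under Theorem \ref{main} to multiplication by $\sum_{i=1}^n\epsilon(\ze_i)$ on $\cL_n^{ba}$.

$1)$ The group $e^{itH}$ implements the time evolution of the infinite chain with Hamiltonian $\mathsf H$.

$2)$ The vector $1_a$ defines a ground state, and $\cF_{aa}$ is its GNS space.

$3)$ On the orthogonal complement of $1_a$ in $\cF_{aa}$, the spectrum of $H$ is absolutely continuous. It equals $\bigcup_{n=2,4,\dots}[\,n\min\epsilon,\ n\max\epsilon\,]$.
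\end{thm}

\pf 1) Let $O$ be a local operator. The $T(w)$ commute by Theorem \ref{transfer}, so after a translation we may assume that $O$ is supported on the sites $2,\dots,n-2$. By the exchange relation, on each $\bar V_a$ and up to a phase,
\[
\Phi^{[n]}\Phi(w)=\mathsf R(w)\,\Phi(w)\Phi^{[n]}.
\]
Here $\mathsf R(w)$ is a product of $n$ factors $R_W(w)$, one for each neighbouring pair in $W^{\otimes(n+1)}$. For $w=e^{i\theta}$,
\[
\mathsf R(w)^{-1}(O\otimes1)\mathsf R(w)=O\otimes1+i\theta\Bigl[\sum h,\,O\otimes1\Bigr]+O(\theta^2).
\]
The first two terms act trivially on the factor produced by $\Phi(w)$. Therefore $\mathsf U(\theta)=T^{-1}T(e^{i\theta})$ satisfies, in the operator norm,
\[
\mathsf U(\theta)\,O\,\mathsf U(\theta)^{-1}=O+i\theta[\mathsf H,O]+O(\theta^2).
\]

By Theorem \ref{transfer}, $\mathsf U(\theta)$ is multiplication by $\prod_i\tau(e^{i\theta}\ze_i)/\tau(\ze_i)$. So $(\mathsf U(\theta)-1)/i\theta$ is a multiplication operator which converges pointwise to $H$ and is dominated by a constant times $H$. It converges on a vector exactly when that vector is in the domain of $H$. It follows that $O$ preserves this domain and that $[H,O]=[\mathsf H,O]$ there. The local operators form a core for the generator of the time evolution \cite[Theorem 6.2.4]{BR}. This proves 1).

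2) We have $H\geq0$ and $H1_a=0$, so $1_a$ defines a ground state. For the cyclicity it suffices to show that the operators at the sites $n\geq1$ act irreducibly on $\bar V_a$. Let $Y$ be a bounded operator on $\bar V_a$ commuting with them. For each $l$ we have $Y=T^lY_l$, where $Y_l$ has the same operator norm as $Y$. By H\"older's inequality for Schatten norms, the vectors $q^{N/2}Y_lq^{-N/2}$ are bounded in $\cF$ uniformly in $l$.

Conjugation by $q^{N/2}$ corresponds to the continuation $F(\ze)\mapsto F(q^{1/2}\ze)$ in the overall scaling variable. The function $\tau$ is holomorphic and non-constant on $q\leq|\ze|\leq1$. It has modulus one on the boundary, since $\tau(q\ze)=-\tau(\ze)^{-1}$. Hence $|\tau|\leq\gamma<1$ on $|\ze|=q^{1/2}$. By Theorem \ref{transfer}, the component of $q^{N/2}Yq^{-N/2}$ orthogonal to the vacuum has norm $O(\gamma^l)$ for every $l$. So $Y$ is a scalar.

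3) Closed paths have even length, and $\sum_i\epsilon(\ze_i)$ is a non-constant real analytic function on $\T^n$. The assertion follows from Theorem \ref{main}. \qed

\rem For local operators $O$ and $O'$, Theorems \ref{main} and \ref{hamiltonian} expand the correlation function $\la O1_a,e^{-itH}O'1_a\ra$ as a sum of $n$-particle integrals. By the Cauchy-Schwarz inequality, this form factor expansion converges absolutely. The convergence is uniform in the time and under translations of $O$ and $O'$.

\subsection{The Fusion RSOS Models}

Let $l\geq1$, and let $V'_0,\dots,V'_l$ be the integrable modules of level $l$. The $k$-fused RSOS model with $r=k+l+2$ has elliptic Boltzmann weights of nome $p=q^{2r}$. Its space of states is defined in \cite[(2.2), (2.5)]{JMO}. In the Hilbert space form, it is the space $\cF_{m'b,ma}$ of $U$-linear matrices
\[
X:V'_m\otimes V_a\longrightarrow V'_{m'}\otimes V_b\qquad\text{with}\qquad\tr(q^{2N}X^*X)<\infty,
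\]
where $N$ is the total degree. The pairs $(m',b)$ and $(m,a)$ label the ground states at the two ends of the row. The transfer matrix is obtained by applying $T(w)$ to the second tensor factor.

\begin{thm}\label{rsos}
There is a unitary isomorphism of $\cF_{m'b,ma}$ with the direct sum over $n\geq0$ of the spaces of square integrable functions
\[
F(\ze_1,\dots,\ze_n\,|\,m_0,\dots,m_n\,|\,a_0,\dots,a_n),\qquad\ze\in\T^n,
\]
with the following properties. The sequence $(m_i)$ is a restricted path of level $l$ from $m$ to $m'$, and $(a_i)$ is one of level $k$ from $a$ to $b$. The parity of $F$ in $\ze_i$ is that of $(m_{i-1}-m_i+a_{i-1}-a_i)/2$. The function $F$ is symmetric with respect to the product of the type I exchange matrix of level $l$ and the type II exchange matrix of level $k$. The transfer matrix acts by $F\mapsto\prod_i\tau(w\ze_i)\,F^\flat$.
\end{thm}

\pf Regard $X$ as a map $\widetilde X:V'_m\to\bar V'_{m'}\otimes\cF_{ba}$. By the usual duality, $X$ is $U$-linear if and only if $\widetilde X$ is. By Lemma \ref{adjoint},
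\[
\tr(q^{2N}X^*X)=\tr_{V'_m}(q^{2N})\,\|\widetilde Xu'_m\|^2,
\]
where $u'_m$ is the highest weight vector.

Decompose $\cF_{ba}$ by Theorem \ref{main}. Pairing the intertwining relations with the vectors $\iota(F)$ and using Lemma \ref{adjoint}, we see that $\widetilde X$ is $U$-linear exactly when each of its $n$-particle components is. Thus $\widetilde X$ is a square summable sequence of symmetric functions on $\T^n$. For almost every $\ze$ and each path $(a_i)$, their values are intertwiners
\[
V'_m\longrightarrow\bar V'_{m'}\otimes V_{\ze_1}\otimes\cdots\otimes V_{\ze_n}.
\]

Now apply Lemma \ref{typeI} $n$ times, at level $l$ and with $s=1$. The space on the right is the orthogonal sum of the images of the isometries
\[
\Phi_{m_0m_1}(\ze_1^{-1})\cdots\Phi_{m_{n-1}m_n}(\ze_n^{-1}),\qquad m_0=m'.
\]
By Lemma \ref{adjoint}, those with $m_n=m$ form an orthonormal basis of the intertwiners. We let $F$ be the coordinates in this basis.

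The component $v_\vep$ of $\Phi_{m_{i-1}m_i}(\ze_i^{-1})$ has the parity of $(m_{i-1}-m_i+\vep)/2$. Together with \eqref{parity}, this gives the parity of $F$. The matrix $S_i$ is the product of the $R$ matrix on $V_{\ze_i}\otimes V_{\ze_{i+1}}$ and the type II exchange matrix on the path $(a_i)$. On our basis, the first factor acts by the type I exchange matrix on the path $(m_i)$. The last assertion is Theorem \ref{transfer}. \qed

\medskip
So every excitation of the fusion RSOS model consists of kinks labelled by two restricted paths, with one dispersion relation and no bound states. The two factors of their exchange matrix have the nomes $q^{2(k+2)}$ and $q^{2(l+2)}$. The second is the nome $p^*=q^{2(r-k)}$ of $U_{q,p}(\slth)$ at level $k$ \cite{K98,K09}.

\section{Discussions}

In this section, we comment on the scope of the results.

The proof of Theorem \ref{main} uses few properties of the vertex operators. They are the adjoint relation \eqref{star}, the location and the residue of the annihilation pole, the holomorphy of $S$ in an annulus together with $S(1)=-1$, and irreducibility. The symmetry under $U$ enters the Wick theorem only in the last step of Proposition \ref{vanish}. We therefore expect the method to apply to other models with one kind of particle, such as the eight-vertex model in the regime without bound states. For algebras of higher rank there are bound state poles inside the annulus. They add terms to \eqref{left}, and we have not treated them.

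For the RSOS models we have taken the space of states and the transfer matrix as they are defined in \cite{JMO}, and $r$ is an integer. We do not identify this space with the cohomology of the Fock modules of $U_{q,p}(\slth)$ used in \cite{K98}. For generic $r$ our argument would require a substitute for the positive inner product.

Theorem \ref{hamiltonian} describes the spin chain completely in the sectors $\cF_{ba}$. We make no claim that these sectors contain all ground states of the chain. We have also not proved that the states $\iota(F)$ with ordered velocities are the incoming and outgoing states of time-dependent scattering theory. Given that identification, Theorem \ref{main} would be asymptotic completeness in the usual sense.

\appendix
\section{Proof of Proposition \ref{normalgrowth}}

The case $n=0$ is trivial. The case $n=1$ follows from Theorem \ref{growth}, since $|j|=|m'-m|\leq m+m'$. Let $n\geq2$, and assume the proposition for fewer variables. We prove two estimates and interpolate between them.

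\begin{lem}\label{A1}
For every $\eta>0$ we have $\|P_{m'}\,\no F\,P_m\|\leq Cq^{-2\eta(m+m')}q^{-(1/2+2\eta)\|j\|}$.
\end{lem}

\pf Write $F=\xi\otimes F'$, so that $\no F=\phi(\xi)\,\no{F'}-\no{\partial_\xi F'}$. In the first term the intermediate degree is $m''=m'-j_1\leq m'+|j_1|$. By Theorem \ref{growth} and induction, the norm of this term is at most $Cq^{-\|j\|/2-\eta(m+2m'')}$, which is of the required size.

For the second term, take $\delta$ from the proposition for $n-2$ and $\eta$, and let $0<\delta'<\min(\delta,\eta,1/2)$. Consider the closed polyannulus $q^{1/2-\delta'}\leq|\ze_i|\leq q^{-1/2+\delta'}$. By Cauchy's estimates and induction,
\[
\|P_{m'}\,\no{\partial_\xi F'}\,P_m\|\leq Cq^{-\eta(m+m')}\sup|\partial_\xi F'|,
\]
with the supremum over this set. There each $\sigma F'$ is bounded by $Cq^{-(\|j\|-|j_1|)/2}$. Taking the coefficient of $\ze^{-j_1}$ in the first variable gains a factor $q^{(1/2-\delta')|j_1|}$. The prefactor in \eqref{contraction} is at most $Cq^{-|j_1|}$. Hence the supremum is at most $Cq^{-(1/2+\eta)\|j\|}$. \qed

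\begin{lem}\label{A2}
There are constants $C$ and $L\geq1$ such that $\|P_{m'}\,\no F\,P_m\|\leq CL^{m+m'}$ for all monomials $F$ in $n$ variables.
\end{lem}

\pf Let $v,v'$ be unit vectors of degrees $m,m'$. It suffices to bound $\cG=\cG_{v',v}$ on $\T^n$ by $CL^{m+m'}$.

Choose a small $\rho>0$ such that $S$ has no pole on the circles $|x|=\rho^i$, $0<|i|<n$. For $\sigma\in\mathfrak S_n$, let $\T_\sigma$ be the torus $|\ze_{\sigma(i)}|=\rho^{(n+1)/2-i}$. In the series for $\cG$, the term with intermediate degrees $m_1,\dots,m_{n-1}$ carries the monomial
\[
\ze_1^{-m'}\ze_n^{m}\prod_{i=1}^{n-1}(\ze_i/\ze_{i+1})^{m_i}.
\]
By Theorem \ref{growth}, its coefficient is $O(q^{-2(m+m'+\sum m_i)})$. For $\rho<q^2$ this gives $|\cG|\leq CL^{m+m'}$ on $\T_{\rm id}$. The exchange relation gives the same bound on every $\T_\sigma$.

The logarithmically convex hull of these tori is compact and contains $\T^n$. By Proposition \ref{quoted} 2), there is a product $Q$ of factors $1-\gamma\ze_i/\ze_j$, independent of $v$ and $v'$, such that $Q\cG$ is holomorphic near this hull. By Proposition \ref{analytic} 2), we can choose $Q$ without zeros on $\T^n$. The logarithm of the maximum of $|Q\cG|$ over a torus is a convex function of the logarithms of the radii. Hence $Q\cG$, and therefore $\cG$, is bounded by $CL^{m+m'}$ on $\T^n$. \qed

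\medskip
\noindent{\it Proof of Proposition \ref{normalgrowth}.} Let $0<\theta<1$. Take the geometric mean of Lemma \ref{A1} with $\eta=\theta/8$ and Lemma \ref{A2}, with the weights $1-\theta$ and $\theta$. Since $(1-\theta)(1/2+\theta/4)\leq1/2-\theta/4$, we obtain
\[
\|P_{m'}\,\no F\,P_m\|\leq C\,(Lq^{-1/4})^{\theta(m+m')}\,q^{-(1/2-\theta/4)\|j\|}.
\]
For small $\theta$ this is the required estimate, with $\delta=\theta/4$. \qed

\end{document}
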